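# Periodic sources follow every orbit in the Julia set of a rational map: a Dirichlet integral technique

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that for an arbitrary rational map every orbit of length $n$ in the Julia set is followed by the orbit of a source of period $n$, with a mean error tending to $0$ uniformly as $n\to\infty$. Orbits of sources are dense among all invariant probability measures on the Julia set, those with zero Lyapunov exponent included. A stronger version, for inverse branches, gives the almost specification property, the equality of preimage and topological pressure for all continuous potentials, and a large deviation principle. Nothing is assumed about critical orbits or indifferent cycles.*

## Introduction

Throughout, $f$ is a rational map of degree $d\ge2$ and $J$ is its Julia set. A *source* is a point $p$ such that $f^n(p)=p$ and $|(f^n)'(p)|>1$ for some $n\ge1$. We write $M(f)$ for the set of $f$-invariant Borel probability measures on $J$, with the weak\* topology. The spherical metric $\rho$ is normalized so that the sphere has diameter $\pi$ and area $4\pi$. Two orbits of length $n$ are compared by their mean distance
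$$\bar\rho_n(x,y)=\frac1n\sum_{k=0}^{n-1}\rho\big(f^k(x),f^k(y)\big).$$

Our main result is a closing lemma which needs no hyperbolicity.

**Theorem A.** *For every rational map $f$ there are $n_0$ and a sequence $\varepsilon_n\to0$ such that for every $n\ge n_0$ and every $x\in J$ there is a source $p=f^n(p)$ with*
$$\bar\rho_n(x,p)\le\varepsilon_n .$$
*The measures equidistributed on orbits of sources are dense in $M(f)$.*

Fatou and Julia showed that sources are dense in $J$. Przytycki and Zdunik [PZ] showed that the sources lying in the boundary of an immediate basin are dense in that boundary. These theorems locate the sources, whereas Theorem A describes their orbits.

The known closing lemma, on which [PZ] builds, is the holomorphic version of Katok's ([K], [PU, Chapter 11]). It approximates an ergodic measure $\mu$ by sources provided that $\chi(\mu)=\int\log|f'|\,d\mu$ is positive. On $J$ one always has $\chi(\mu)\ge0$ by [P2]. But measures with $\chi(\mu)=0$ do occur, for instance at Cremer points, on boundaries of Siegel discs and on the Feigenbaum attractor. If such a measure exists, then by [PRS1] there are sources with arbitrarily small exponents, but that result does not say where their orbits go.

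For mixing interval maps, density of periodic measures follows from the specification property ([B], [S]). For rational maps the difficulty is that pullbacks of small discs need not shrink. The geometry of the sets responsible for this is understood only in special cases; see [DLZ] and [PM] for recent work on them.

We therefore do not try to control any single inverse branch. We consider all of them at once, through the function
$$u_{x,n}(z)=\min\{\bar\rho_n(x,y):\ f^n(y)=z\}.$$
Its Dirichlet integral is at most $4\pi$, whatever $f$, $x$ and $n$ are. For suitable $n$ it is small on a continuum of definite size which meets $J$. A bounded number of steps later, this forces it to be small on much of a fixed expanding Cantor set, and there the orbit can be closed.

The proof also allows orbits to be joined together.

**Complement to Theorem A.** (a) *For any points $x_1,x_2,\ldots\in J$ and integers $n_1,n_2,\ldots\ge n_0$ there is $y\in J$ such that*
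$$\bar\rho_{n_i}\big(x_i,f^{n_1+\dots+n_{i-1}}(y)\big)\le\varepsilon_{n_i}\quad\text{for all } i .$$
*If the sequences are finite, $y$ can be taken to be a source fixed by $f^{\sum n_i}$.*

(b) *For every $\varepsilon>0$ there are $N_0$ and a compact, forward invariant, uniformly expanding set $\Lambda\subset J$ with the following property. For every $x\in J$ there is $y\in\Lambda$ such that $\bar\rho_N(x,y)\le\varepsilon$ for all $N\ge N_0$.*

Part (a) gives the almost specification property for every rational map on its Julia set. We shall also deduce that, for every continuous potential $\varphi$, the preimages of any point of $J$ compute the topological pressure $P(\varphi)$ and obey a large deviation principle. The pressure formula was known for Hölder potentials with $\sup\varphi<P(\varphi)$, or with this property for an iterate ([DU], [P1], [IR]). Its analogue for $-t\log|f'|$ is in [PRS2]. Large deviation upper bounds appear in [PoS], and the full principle was proved in [CR] for topological Collet–Eckmann maps and Hölder potentials.

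We do not settle the question raised in [PZ] whether every source in the boundary of an immediate basin $A$ is accessible from $A$. Nor do we know whether, for $x\in\partial A$, the source in Theorem A can be found in $\partial A$. If $A$ is completely invariant, then $\partial A=J$ and all our sources are accessible, see [P3].

Section 1 contains the estimates of Dirichlet integrals. In Section 2 we turn them into Theorem B, on inverse branches, from which Theorem A and its Complement follow. Section 3 contains Theorem C, on pressure and large deviations.

## Section 1. Dirichlet integrals and backward orbits.

We shall use the classical fact that for every $r>0$ there is $m(r)$ such that
$$f^m(B(a,r))\supset J\qquad\text{for all } a\in J,\ m\ge m(r). \tag{1}$$
Fix a Lipschitz constant $L>1$ of $f$ in the metric $\rho$.

Let $\mathcal D$ be the class of continuous real functions $v$ on the sphere which are locally Lipschitz outside a finite set and have finite Dirichlet integral
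$$E(v)=\int|\nabla v|^2\,dA .$$
Here $dA$ is the spherical area. The Dirichlet integral is conformally invariant.

Its behaviour under summation over preimages has been used to study transfer operators, see [DS]. If one takes the minimum over preimages instead, the degree drops out.

**Lemma 1.** *Let $\varphi_0,\dots,\varphi_{n-1}\in\mathcal D$ and*
$$u(z)=\min_{f^n(y)=z}\ \sum_{k=0}^{n-1}\varphi_k(f^k(y)).$$
*Then $u\in\mathcal D$ and $E(u)^{1/2}\le\sum_k E(\varphi_k)^{1/2}$. In particular $E(u_{x,n})\le4\pi$.*

**Proof.** The fibres of $f^n$ vary continuously, so $u$ is continuous. Outside a finite set it is locally the minimum of finitely many Lipschitz functions.

Remove finitely many smooth arcs from the sphere, so that what remains is a simply connected domain $\Omega$ without critical values of $f^n$. Let $G_i$, $1\le i\le d^n$, be the branches of $f^{-n}$ on $\Omega$. Split $\Omega$ into disjoint Borel sets $\Omega_i$ such that on $\Omega_i$ the minimum is attained at $y=G_i(z)$.

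Two locally Lipschitz functions have the same gradient almost everywhere on the set where they agree. Minkowski's inequality and conformal invariance therefore give
$$E(u)^{1/2}\le\sum_k\Big(\sum_i\int_{\Omega_i}|\nabla(\varphi_k\circ f^k\circ G_i)|^2dA\Big)^{1/2}
=\sum_k\Big(\sum_i\int_{f^kG_i(\Omega_i)}|\nabla\varphi_k|^2dA\Big)^{1/2}.$$
For fixed $k$ the sets $f^kG_i(\Omega_i)$ are pairwise disjoint, because $f^{n-k}$ maps them onto the disjoint sets $\Omega_i$. Hence the $k$-th term is at most $E(\varphi_k)^{1/2}$.

For the last assertion take $\varphi_k=\frac1n\rho(\,\cdot\,,f^k(x))$, for which $E(\varphi_k)=4\pi/n^2$. ∎

The next lemma is a standard form of the Poincaré inequality. It concerns probability measures $\nu$ on the sphere which satisfy, for some $C,\alpha>0$,
$$\nu(B(z,r))\le Cr^\alpha\qquad\text{for all } z \text{ and } r. \tag{2}$$

**Lemma 2.** *If $\nu$ satisfies (2), then for every $v\in\mathcal D$*
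$$\Big|\int v\,d\nu-\frac1{4\pi}\int v\,dA\Big|\le C'E(v)^{1/2},$$
*where $C'$ depends only on $C$ and $\alpha$.*

**Proof.** Integrating $|\nabla v|$ along the geodesics issuing from $z$ gives
$$\Big|v(z)-\frac1{4\pi}\int v\,dA\Big|\le\frac1{2\pi}\int\frac{|\nabla v(w)|}{\rho(z,w)}\,dA(w).$$
Integrate this with respect to $\nu$ and apply the Cauchy–Schwarz inequality. It remains to note that, with an absolute constant $c$,
$$\int\Big(\int\frac{d\nu(z)}{\rho(z,w)}\Big)^2dA(w)\le c\iint\Big(1+\log^+\frac1{\rho(z,z')}\Big)d\nu(z)\,d\nu(z'),$$
and that (2) bounds the right-hand side. ∎

The following lemma is the main step. Its third part is modelled on the proof that Julia sets are uniformly perfect [MR].

**Lemma 3.** *Let $\nu$ satisfy (2). For every $x\in J$ and $\varepsilon>0$ there are arbitrarily large $n$ such that*
$$\nu(\{u_{x,n}<4\varepsilon\})\ge\tfrac12 .$$

**Proof.** Fix $0<\kappa<\min\{\operatorname{diam}J,\,1/L\}$. We may assume that $2\varepsilon<\kappa$. By Lemma 2 there is $\eta>0$ such that
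$$\Big|\int v\,d\nu-\int v\,d\nu'\Big|\le\tfrac12 \tag{3}$$
whenever $v\in\mathcal D$, $E(v)\le\eta$, and $\nu'$ is a probability measure with $\nu'(B(z,r))\le2r/\kappa$ for all $z,r$. Choose an integer $K$ so large that
$$\frac{12\pi}K+\frac{4\pi}{K\varepsilon^2}\le\eta,\qquad\frac{24\pi^2}{K^2}\le\varepsilon^2. \tag{4}$$

*Step 1: a continuum on which $u_{x,n}$ is small.* Let $B$ be a small closed disc centred at $x$. The iterates of $f$ are not normal at $x$, so there is a least $n$ such that $f^n(B)\not\subset B(f^n(x),\varepsilon)$. By shrinking $B$ we can make this $n$ as large as we wish.

Put $u=u_{x,n}$ and $a=f^n(x)\in J$. For $y\in B$ we have $\bar\rho_n(x,y)\le\varepsilon$, since only the times $k<n$ enter the sum. Thus $u\le\varepsilon$ on $f^n(B)$. This connected set meets every circle centred at $a$ of radius at most $\varepsilon$.

*Step 2: a circle, and a function with small Dirichlet integral.* Rotate the sphere to obtain a coordinate $\zeta$ vanishing at $a$, and write $\zeta=\tan(\varepsilon/2)\,e^{-s+i\theta}$. The circles centred at $a$ of radius at most $\varepsilon$ are given by $s=\text{const}\ge0$. In these coordinates the Dirichlet integral is $\iint(u_s^2+u_\theta^2)\,ds\,d\theta$.

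By Lemma 1, one of the $K$ annuli $\{jK<s<(j+1)K\}$, $0\le j<K$, contributes at most $4\pi/K$ to $E(u)$. Call it $R$. The middle third of $R$ contains a circle $S=\{s=\text{const}\}$ on which $u$ is Lipschitz and $\int u_\theta^2\,d\theta\le12\pi/K^2$. By the Cauchy–Schwarz inequality and (4), the oscillation of $u$ on $S$ is at most $\varepsilon$. Together with Step 1 this gives
$$u\le2\varepsilon\quad\text{on } S .$$

Let $\tau$ be the continuous function which equals $1$ on the middle third of $R$, vanishes outside $R$, and is affine in $s$ on each of the other two thirds. Then $E(\tau)=12\pi/K$. Define
$$v=\min\big\{\tau,\ \max\{0,\,3-u/\varepsilon\}\big\}.$$
Then $v\in\mathcal D$, $0\le v\le1$, $v=1$ on $S$, and $u<3\varepsilon$ wherever $v>0$. Since $v$ vanishes outside $R$, (4) gives
$$E(v)\le E(\tau)+\varepsilon^{-2}\int_R|\nabla u|^2dA\le\eta .$$

*Step 3: passing to the large scale.* Let $\Delta$ be the closed disc centred at $a$ and bounded by $S$. Its diameter is less than $\kappa$. Its radius is bounded below in terms of $\varepsilon$ and $K$ only. By (1) there is a least $m\ge1$ with $\operatorname{diam}f^m(\Delta)>\kappa$, and this $m$ is bounded independently of $n$.

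By minimality, $\operatorname{diam}f^m(\Delta)\le L\kappa<\pi$. So the diameter is attained at boundary points of $f^m(\Delta)$. These lie in $f^m(S)$, because $f^m$ is open. Thus the curve $f^m(S)$ contains two points $b,b'$ with $\rho(b,b')>\kappa$.

Follow the curve from $b$, and assign to each $t\in[0,\kappa]$ the first point at distance $t$ from $b$. Let $\nu'$ be the image of normalized Lebesgue measure under this assignment. It is carried by $f^m(S)$ and satisfies $\nu'(B(z,r))\le2r/\kappa$.

Now put $v^*(z)=\max\{v(w):f^m(w)=z\}$. Lemma 1, with $\varphi_0=-v$ and the other functions zero, gives $E(v^*)\le\eta$. As $v^*=1$ on $f^m(S)$, it follows from (3) that $\int v^*d\nu\ge\frac12$. Since $v^*\le1$,
$$\nu(\{v^*>0\})\ge\tfrac12 .$$
If $v^*(z)>0$, then $z=f^{n+m}(y)$ for some $y$ with $\bar\rho_n(x,y)<3\varepsilon$. Hence $u_{x,n+m}(z)\le3\varepsilon+\pi m/n$, which is less than $4\varepsilon$ when $n$ is large. So $n+m$ has the required property. ∎

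## Section 2. Return branches, the proof of Theorem A.

Let $D=\{|z|<r\}$ be a disc with $0\in J$. A *return branch of order $n$* is a holomorphic map $F:D\to\frac12D$ such that $f^n\circ F=\mathrm{id}$. We shall use the following elementary properties.

A composition of return branches is a return branch, and the orders add. Distinct return branches of the same order have disjoint images.

By the Schwarz lemma, every return branch contracts the hyperbolic metric of $D$ by a factor of at least $2$. Hence it has a fixed point, which is a source. Moreover, the image of a composition of $j$ return branches has diameter $O(2^{-j})$.

Consequently, for an infinite sequence $F_1,F_2,\dots$ of orders $n_1,n_2,\dots$, the nested sets $F_1\circ\dots\circ F_j(\frac12\overline D)$ shrink to a point $y\in J$. We say that the sequence *codes* $y$. Then
$$f^{n_1+\dots+n_{i-1}}(y)\in F_i(D)\quad\text{for all } i. \tag{5}$$

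**Lemma 4.** *After a rotation of the sphere, $D$ can be chosen so that:*

(a) *$D$ is disjoint from a forward invariant set $O$ with at least three points;*

(b) *there are return branches of every order $n\ge n_0$, for some $n_0$;*

(c) *there are two distinct return branches $H_0,H_1$ of the same order $t$.*

**Proof.** There are infinitely many cycles of sources, and each critical orbit meets at most one cycle. So we can choose a source which lies on no critical orbit. Move it to $0$, and let $s$ be its period. Let $O$ be a union of three other cycles.

Choose a disc $D_0$ centred at $0$ and disjoint from $O$, on which the branch $F_0$ of $f^{-s}$ fixing $0$ satisfies $|F_0(z)|\le\lambda|z|$ with $\lambda<1$. Take an open disc $W\subset D_0\setminus\{0\}$ which meets $J$. By (1), $0\in f^m(W)$ for all $m\ge m_0$, for some $m_0$.

The point $0$ is not a critical value of any iterate. So for $m_0\le m<m_0+s$ there is a branch $G_m$ of $f^{-m}$ near $0$ with $G_m(0)\in W$. Take $D\subset D_0$ so small that each $G_m$ maps $D$ into $W$.

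For all large $j$, the map $F_0^j\circ G_m$ is a return branch of order $m+js$. This proves (b). If $s$ divides $m$, then $F_0^{\,j+m/s}$ is a return branch of the same order. It fixes $0$, while $F_0^j\circ G_m$ does not. This proves (c). ∎

Fix such a disc $D$ from now on.

**Theorem B.** *There is a sequence $\varepsilon_n\to0$ such that for every $n\ge n_0$ and every $x\in J$ there is a return branch $F$ of order $n$ with*
$$\bar\rho_n(x,F(z))\le\varepsilon_n\quad\text{for all } z\in D .$$

We first find one branch, of an order which we do not prescribe. The way of closing the orbit, by keeping away from critical values and then passing to the large scale along an expanding set, follows [PRS2].

**Lemma 5.** *For every $x\in J$ and $\varepsilon>0$ there is a return branch $F$, of some order $N$, such that $\sup_{z\in D}\bar\rho_N(x,F(z))<\varepsilon$.*

**Proof.** Let $Y\subset J\cap\frac12\overline D$ be the set of points coded by sequences of $H_0$ and $H_1$. Let $\nu$ be the image on $Y$ of the $(\frac12,\frac12)$ Bernoulli measure.

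The sets $H_0(\frac12\overline D)$ and $H_1(\frac12\overline D)$ are at some distance $c>0$. By (5), two points whose codes differ in one of the first $j$ places are at distance at least $cL^{-tj}$. So a set of smaller diameter has measure at most $2^{-j}$. Thus $\nu$ satisfies (2) for some $C,\alpha>0$.

By (1), fix $l$ with $f^l(\frac14D)\supset J$, and put $x'=f^l(x)$. By Lemma 3 there are arbitrarily large $n$ with
$$\nu(\{u_{x',n}<\varepsilon/2\})\ge\tfrac12 .$$
Below, $n$ tends to infinity through these values.

Put $r_n=n^{-2/\alpha}$. The map $f^{l+n}$ has at most $(2d-2)(l+n)$ critical values. By (2), the set of points within Euclidean distance $r_n$ of them has $\nu$-measure $O(1/n)$. So for large $n$ there is $w\in Y$ with $u_{x',n}(w)<\varepsilon/2$, such that the disc $B=\{|z-w|<r_n\}$ lies in $D$ and contains no critical value of $f^{l+n}$.

Choose $y'\in f^{-n}(w)$ with $\bar\rho_n(x',y')<\varepsilon/2$. Since $y'\in J$, there is $y\in\frac14D$ with $f^l(y)=y'$. Let $G$ be the branch of $f^{-(l+n)}$ on $B$ with $G(w)=y$.

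The maps $f^k\circ G$, $0\le k\le l+n$, omit $O$, because $O$ is forward invariant and disjoint from $B$. Apply Montel's theorem to the maps $\zeta\mapsto f^kG(w+r_n\zeta)$ of the unit disc. For $B'=\{|z-w|<r_n/n\}$ it gives
$$\delta_n:=\max_{0\le k\le l+n}\operatorname{diam}f^kG(B')\longrightarrow0 .$$

Let $H$ be the composition of the first $j$ branches in the code of $w$. Then $w\in H(D)$, and we can choose $j=O(\log n)$ so that $H(D)\subset B'$. Put $F=G\circ H$ and $N=l+n+jt$.

The set $F(D)$ contains $y\in\frac14D$ and has diameter at most $\delta_n$. Hence for large $n$ the map $F$ is a return branch of order $N$. For every $z\in D$,
$$N\bar\rho_N(x,F(z))\le\pi l+n(\varepsilon/2+\delta_n)+\pi jt .$$
The right-hand side is at most $\frac34N\varepsilon$ when $n$ is large. ∎

**Proof of Theorem B.** Fix $\varepsilon>0$. A branch which satisfies the conclusion of Lemma 5 for $x$ satisfies it for all points near $x$. By compactness of $J$, finitely many branches serve all points of $J$. Let $N_*$ be the largest of their orders.

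Let $x\in J$ and $n\ge n_0$, and put $t_0=0$. As long as $n-t_{i-1}\ge n_0+N_*$, choose a branch $F_i$ serving the point $f^{t_{i-1}}(x)$, and let $t_i$ be $t_{i-1}$ plus its order. The process stops at an index $j$ with $n_0\le n-t_j<n_0+N_*$.

By Lemma 4(b) there is a return branch $F_{j+1}$ of order $n-t_j$. Then $F=F_1\circ\dots\circ F_{j+1}$ has order $n$, and
$$\bar\rho_n(x,F(z))\le\varepsilon+\frac{\pi(n_0+N_*)}n\quad\text{for all } z\in D .$$
Define $\varepsilon_n=\sup_{x\in J}\min_F\sup_{z\in D}\bar\rho_n(x,F(z))$, where $F$ runs over the finitely many return branches of order $n$. We have shown that $\limsup\varepsilon_n\le\varepsilon$, and $\varepsilon$ was arbitrary. ∎

**Proof of Theorem A and of the Complement.** For the first assertion of Theorem A, take the fixed point of the branch given by Theorem B.

For part (a) of the Complement, let $F_i$ be the branch given by Theorem B for $x_i$ and $n_i$. Take the point coded by $F_1,F_2,\dots$ and use (5). In the finite case take the fixed point of the composition.

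For part (b), choose $n\ge n_0$ with $\varepsilon_n\le\varepsilon/2$. Let $X$ be the compact set of points coded by sequences of return branches of order $n$. On $X$ the map $f^n$ expands the hyperbolic metric of $D$ by a factor of at least $2$. So $\Lambda=X\cup f(X)\cup\dots\cup f^{n-1}(X)$ is forward invariant and uniformly expanding. The construction in (a), with $n_i=n$ and $x_i=f^{(i-1)n}(x)$, gives $y\in X$ with
$$\bar\rho_N(x,y)\le\varepsilon_n+\pi n/N .$$
This is at most $\varepsilon$ for $N\ge2\pi n/\varepsilon$.

It remains to prove density in $M(f)$. Write $e_n(x)=\frac1n\sum_{k<n}\delta_{f^k(x)}$ for the empirical measure. For a Lipschitz function $\psi$,
$$\Big|\int\psi\,de_n(x)-\int\psi\,de_n(y)\Big|\le\operatorname{Lip}(\psi)\,\bar\rho_n(x,y). \tag{6}$$
Finite convex combinations $\mu=\sum a_i\mu_i$ of ergodic measures, with $a_i>0$, are dense in $M(f)$. Given one, choose points $x_i$ with $e_n(x_i)\to\mu_i$, and apply (a) with $n_i=\lfloor a_in\rfloor$. By (6), the measures on the orbits of the resulting sources converge to $\mu$ as $n\to\infty$. ∎

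**Remark 6.** If $\chi(\mu)=0$, the exponents of the approximating sources tend to $0$. Indeed they are positive, and $\chi$ is upper semicontinuous on $M(f)$. So in this case too, as in Katok's, both the measure and its exponent are approximated.

**Remark 7.** Since ergodic measures are dense in it, $M(f)$ is the Poulsen simplex [LOS] for every rational map.

By Markov's inequality, the orbits in (a) are $\sqrt{\varepsilon_{n_i}}$-close at all but $n_i\sqrt{\varepsilon_{n_i}}$ of the times. This is the almost product property of Pfister and Sullivan, also called almost specification. Their theorems [PfS1], [PfS2] thus apply to every $\mu\in M(f)$. The measure $\mu$ is a limit of ergodic measures whose entropies tend to its entropy $h_\mu$. Also, the set $\{x\in J:e_n(x)\to\mu\}$ has Bowen topological entropy $h_\mu$.

**Remark 8.** Let $g\to f$ among rational maps of degree $d$. Sources persist, so by Theorem A every element of $M(f)$ is a limit of elements of $M(g)$.

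Conversely, a limit of elements of $M(g)$ is $f$-invariant and gives no mass to the attracting cycles of $f$. If $f$ has no Siegel disc or Herman ring, Poincaré recurrence and the classification of Fatou components show that it is carried by $J$. Hence $g\mapsto M(g)$ is continuous in the Hausdorff metric at every such $f$. This includes parabolic maps, at which the Julia set itself is discontinuous.

## Section 3. Pressure and large deviations.

Let $\mathcal P$ be the space of all Borel probability measures on $J$. For a continuous $\varphi:J\to\mathbb R$, a set $\mathcal G\subset\mathcal P$ and $z\in J$ define
$$Z_n(\varphi,\mathcal G,z)=\sum_{\substack{f^n(y)=z\\ e_n(y)\in\mathcal G}}\exp\sum_{k<n}\varphi(f^k(y)),\qquad
P(\varphi,\mathcal G)=\sup_{\mu\in\mathcal G\cap M(f)}\Big(h_\mu+\int\varphi\,d\mu\Big).$$
Preimages are counted with multiplicity, and $\sup\emptyset=-\infty$. By the variational principle, $P(\varphi,\mathcal P)$ is the topological pressure $P(\varphi)$ of $f|_J$.

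**Theorem C.** *Let $f$ be any rational map and $\varphi:J\to\mathbb R$ any continuous function. For every open $\mathcal G\subset\mathcal P$ and every closed $\mathcal F\subset\mathcal P$,*
$$\liminf_{n\to\infty}\frac1n\log\inf_{z\in J}Z_n(\varphi,\mathcal G,z)\ge P(\varphi,\mathcal G),\qquad
\limsup_{n\to\infty}\frac1n\log\sup_{z\in J}Z_n(\varphi,\mathcal F,z)\le P(\varphi,\mathcal F).$$
*In particular $\frac1n\log Z_n(\varphi,\mathcal P,z)\to P(\varphi)$ uniformly in $z\in J$.*

The new part is the lower bound. The upper bound follows known lines (compare [P1], [PoS]), and we include its short proof.

Call a set $(m,\delta)$-*separated* if any two of its points satisfy $\rho(f^k(x),f^k(x'))>\delta$ for some $k<m$. We use the following consequence of Katok's entropy formula [K, Theorem 1.1]. If $\mu$ is ergodic and $\beta>0$, there is $\delta>0$ such that, for all large $m$, every set of $\mu$-measure at least $\frac12$ contains an $(m,\delta)$-separated set with at least $e^{m(h_\mu-\beta)}$ points.

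**Lemma 9.** *Let $\mu\in M(f)$ be ergodic, let $\mathcal G$ be a neighbourhood of $\mu$, and let $\beta>0$. For all large $m$ there are at least $e^{m(h_\mu-\beta)}$ return branches $F$ of order $m$ such that $e_m(F(z))\in\mathcal G$ for all $z\in D\cap J$.*

**Proof.** By the theorems of Birkhoff and Egorov, $e_m(x)\to\mu$ uniformly on some set of measure at least $\frac12$. Take in this set an $(m,\delta)$-separated subset $T$ with at least $e^{m(h_\mu-\beta/2)}$ points. Assign to each $x\in T$ a branch $F_x$ given by Theorem B. By (6), these branches have the required property for large $m$. It remains to show that $x\mapsto F_x$ is at most $e^{o(m)}$-to-one.

Fix $x\in T$, and fix a finite cover of $J$ by sets of diameter at most $\delta$. If $F_{x'}=F_x$, then $\bar\rho_m(x,x')\le2\varepsilon_m$. So $\rho(f^k(x),f^k(x'))>\delta/2$ for at most $4m\varepsilon_m/\delta=o(m)$ times $k<m$. Record these times, and for each of them an element of the cover containing $f^k(x')$.

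Two points with the same record are $\delta$-close at all times $k<m$, so they coincide if both lie in $T$. The number of possible records is $e^{o(m)}$. ∎

**Proof of Theorem C.** *The lower bound.* Fix $\mu\in\mathcal G\cap M(f)$ and $\beta>0$. Shrink $\mathcal G$ so that the integral of $\varphi$ exceeds $\int\varphi\,d\mu-\beta$ throughout $\mathcal G$.

By the ergodic decomposition, $\mathcal G$ contains a convex combination $\sum_{i=1}^sa_i\mu_i$ of ergodic measures, with $a_i>0$ and $\sum a_ih_{\mu_i}>h_\mu-\beta$. Choose neighbourhoods $\mathcal G_i$ of $\mu_i$ so that the closure of $\sum a_i\mathcal G_i$ lies in $\mathcal G$.

Fix $l$ with $f^l(D)\supset J$, and write $n-l=m_1+\dots+m_s$ with $m_i/n\to a_i$. Given $z\in J$, choose $z'\in D\cap J$ with $f^l(z')=z$. Let $F_i$ run over the branches of order $m_i$ which Lemma 9 provides for $\mu_i$ and $\mathcal G_i$.

The points $y=F_1\circ\dots\circ F_s(z')$ are distinct elements of $f^{-n}(z)$. They satisfy $e_n(y)\in\mathcal G$ once $n$ is large, independently of $z$. Hence
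$$\liminf_{n\to\infty}\frac1n\log\inf_zZ_n(\varphi,\mathcal G,z)\ge h_\mu+\int\varphi\,d\mu-3\beta .$$

*The upper bound for $\mathcal F=\mathcal P$.* Let $Q$ be the product of the local degrees of $f$ at its critical points in $J$. None of these points is periodic, so every iterate of $f$ has local degree at most $Q$ at every point of $J$.

Fix $m$. By compactness, if $\delta$ is small, then $f^m$ takes each value at most $Q$ times in each closed disc of radius $\delta$ centred in $J$. So for $x\in J$ the set
$$\{y:\rho(f^k(y),f^k(x))\le\delta\ \text{ for all } k<n\}$$
contains at most $d^mQ^{n/m}$ points of $f^{-n}(z)$, counted with multiplicity. Sum over a maximal $(n,\delta)$-separated subset of $J$, and let $n\to\infty$, then $\delta\to0$, then $m\to\infty$. The definition of topological pressure gives
$$\limsup_{n\to\infty}\frac1n\log\sup_zZ_n(\psi,\mathcal P,z)\le P(\psi)\quad\text{for every continuous }\psi. \tag{7}$$

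*The upper bound in general.* Entropy is upper semicontinuous on $M(f)$ by [L]. Hence $\inf_\psi\big(P(\psi)-\int\psi\,d\mu\big)=h_\mu$ for $\mu\in M(f)$, by [W, Theorem 9.12]. For non-invariant $\mu$ this infimum is $-\infty$, as one sees by taking $\psi$ of the form $g\circ f-g$.

Let $c>P(\varphi,\mathcal F)$. For each $\mu\in\mathcal F$ there is then a continuous $\psi$ with
$$P(\psi)+\int(\varphi-\psi)\,d\mu<c .$$
The same inequality holds on a neighbourhood $\mathcal U$ of $\mu$, so
$$Z_n(\varphi,\mathcal U,z)\le e^{n(c-P(\psi))}Z_n(\psi,\mathcal P,z).$$
Cover the compact set $\mathcal F$ by finitely many such neighbourhoods and apply (7). ∎

**Remark 10.** Let $\mathcal Lg(z)=\sum_{f(y)=z}e^{\varphi(y)}g(y)$ be the transfer operator on $C(J)$. Let $\sigma$ be a probability measure with $\mathcal L^*\sigma=\lambda\sigma$; one exists by the Schauder–Tikhonov theorem. For every Borel set $\mathcal G\subset\mathcal P$,
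$$\sigma(\{y:e_n(y)\in\mathcal G\})=\lambda^{-n}\int Z_n(\varphi,\mathcal G,z)\,d\sigma(z).$$
Theorem C shows, first, that necessarily $\lambda=e^{P(\varphi)}$. It shows, second, that under $\sigma$ the empirical measures satisfy the large deviation principle, with rate $P(\varphi)-h_\mu-\int\varphi\,d\mu$ on $M(f)$ and $+\infty$ elsewhere. For $\varphi=0$ this is the large deviation principle for the measure of maximal entropy of an arbitrary rational map, with rate $\log d-h_\mu$.
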